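\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbT}{\mathbb T}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sM}{\mathsf M}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\gep}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\tmix}{t_{\rm mix}}
\newcommand{\tent}{t_{\rm ent}}
\newcommand{\trel}{t_{\rm rel}}
\newcommand{\CLS}{C_{\rm LS}}

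\begin{document}

\title[The dynamic exponent is zero or at least two]{The Dynamic Exponent of a Lattice Spin System Is Zero or at Least Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Glauber dynamics of an arbitrary translation invariant, finite range interaction on $\bbZ^d$, with finitely many spin values and no hard constraints. We prove a dichotomy. Either the logarithmic Sobolev constant is bounded on all tori, in which case a torus of side $L$ mixes in time $O(\log L)$, or the mixing time and the logarithmic Sobolev constant exceed $cL^2/(\log L)^2$ in every large box and for every boundary condition. In $d=2$ the second alternative also forces the inverse spectral gap to exceed $cL/(\log L)^3$. No monotonicity and no knowledge of the phase diagram is assumed. The main step holds on any graph of bounded degree: one sweep of block updates on scale $b$ contracts the relative entropy, provided that the single site dynamics does so in a time much smaller than $b^2$. It is proved with a test function made of logarithms of conditional expectations, averaged over randomly grown sets.
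\end{abstract}

\maketitle

\section{Introduction}

At high temperature, the Glauber dynamics in a box of side $L$ forgets its initial state after a time of order $\log L$. At a critical point, or where several phases coexist, it is much slower. When the mixing time grows like $L^z$, one calls $z$ the dynamic exponent. The predicted values are $z\approx2.17$ for the critical planar Ising model, and $z=2$ for the shrinking of a droplet of one phase inside another \cite{Lif}. Can some finite range interaction have an exponent strictly between $0$ and $2$? We show that none can.

The classical link between dynamics and statics is that information travels at finite speed. It underlies the theory of the one phase region, where the assumptions are uniform in the boundary condition or the system is attractive \cite{SZ,MO,DSVW}. It also gives the linear bound on the point-to-set length in terms of the relaxation time \cite{MS}. Such arguments stop at the exponent $1$. For instance Zitt \cite{Z}, extending a result of Royer \cite{Ro} on unbounded spins, obtained uniqueness of the Gibbs measure when the logarithmic Sobolev constants for one boundary condition are at most $cL/\log L$.

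Diffusive bounds are known in the $\mathbb L^2$ theory of frustration-free Hamiltonians. The finite size criteria of Knabe type \cite{Kn,An} have threshold $L^{-2}$, but for Glauber dynamics they concern the spectral gap with the \emph{worst} boundary condition. Masaoka, Soejima and Watanabe \cite{MSW} used an inequality of Gosset and Huang \cite{GH} to get $z\ge2$ on the torus when the two point function decays slowly. These methods do not detect a second phase whose probability is $\exp(-cL^{d-1})$. In fact the spectral gap is not expected to obey a diffusive bound in that situation. For the low temperature Ising model with plus boundary condition, the inverse gap is conjectured to be of order $L$ in $d=2$, and it may well be bounded in $d\ge3$ \cite{BM,CMST}.

At coexistence, the lower bounds that we know of use the geometry of a particular model. For the Ising model with plus boundary condition, Bodineau and Martinelli \cite{BM} bounded the logarithmic Sobolev constant from below by $L^2$, and the planar inverse gap by $L$, up to logarithms. Their proof relies on the Wulff construction. Caputo, Martinelli, Simenhaus and Toninelli \cite{CMST} showed that the mixing time is $L^{2+o(1)}$ in $d=2,3$ when the temperature vanishes fast enough with $L$. At fixed temperature, a polynomial upper bound in the plane is due to Ganguly and Gheissari \cite{GG}.\\

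In this paper we treat all finite range interactions at once. Suppose that a single large box, with a single boundary condition, mixes in time less than $cL^2/(\log L)^2$. We prove that all tori then satisfy a uniform logarithmic Sobolev inequality. In particular the diffusive lower bound holds, up to the logarithm, at every point of coexistence and whenever boundary effects decay more slowly than exponentially.

The proof has two parts. In the first (Sections \ref{sec:test} and \ref{sec:proofs}) we replace single site updates during a time $t$ by one sweep of block updates on scale $\sqrt t$. This is an entropy version of the gap amplification of \cite{AAV}. It turns a subdiffusive mixing time into a mixing procedure whose light cone is much smaller than the box. In the second part (Section \ref{sec:criterion}) we use that procedure to build local updates which forget the contents of a box, and we transplant them to all larger tori.

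We have not removed the logarithmic factors. The exponents $2$ and $1$ in our bounds agree with the conjectures for the Ising model quoted above, but we prove no matching upper bounds.

\section{The model and the main results}

\subsection{Spin systems}

Let $\Sigma$ be a finite set with at least two elements. Let $G$ be a finite graph with vertex set $V$ and degrees at most $\Delta\ge1$. For $A\subset V$ we write $A^{+r}$ for the set of sites within graph distance $r$ of $A$, and $\partial A=A^{+1}\setminus A$.

A positive probability measure $\mu$ on $\Sigma^V$ is a \emph{Markov field with constant $K$} if, for every $x$, the law of $\sigma_x$ given the other spins depends only on the neighbors of $x$ and gives mass at least $e^{-K}$ to each value. The law of $\sigma_W$ given $\sigma_{W^c}$ then depends only on $\sigma_{\partial W}$. It is a product over the connected components of $W$, and its atoms are at least $e^{-K|W|}$. We set
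\[
E_Wf=\mu(f\,|\,\sigma_{W^c}),\qquad f_A=\mu(f\,|\,\sigma_A).
\]
The Markov kernel $E_W$ is the \emph{heat bath} on $W$. A \emph{density} is a function $f\ge0$ with $\mu(f)=1$. For $f\ge0$ we write $\Ent f=\mu(f\log f)-\mu(f)\log\mu(f)$.

An \emph{interaction} of range $R\ge1$ is a translation invariant family of functions $u_X:\Sigma^X\to\mathbb R$, indexed by the sets $X\subset\bbZ^d$ of $\ell^\infty$ diameter at most $R$. A \emph{box of side $L$} is the cube $\{1,\dots,L\}^d$, $L>2R$, with a fixed, free or periodic boundary condition. The periodic box is the torus $\bbT_L$. The Gibbs measure of a box is proportional to $\exp(-\sum_Xu_X)$. It is a Markov field on the graph which joins sites at $\ell^\infty$ distance at most $R$, with $K$ and $\Delta$ depending only on the interaction. Distances and diameters in a box always refer to this graph.

\subsection{The Glauber dynamics}

Write $\sigma\sim\sigma'$ if the two configurations differ at exactly one site. We consider generators
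\[
\mathcal Lf(\sigma)=\sum_{\sigma'\sim\sigma}c(\sigma,\sigma')\bigl(f(\sigma')-f(\sigma)\bigr)
\]
which are reversible with respect to $\mu$ and satisfy $k^{-1}\le c(\sigma,\sigma')\le k$ for a fixed $k$. Let $P_t=e^{t\mathcal L}$ and $\cE(\phi)=-\mu(\phi\mathcal L\phi)$. Let $\sigma^{y,a}$ be the configuration $\sigma$ with the spin at $y$ set to $a$, and define
\[
\delta_y\phi(\sigma)=\max_{a,a'}\bigl|\phi(\sigma^{y,a})-\phi(\sigma^{y,a'})\bigr| .
\]
Then $\cE(\phi)$ is comparable to $\sum_y\mu((\delta_y\phi)^2)$, with constants depending on $k$ and $K$.

The inverse spectral gap $\trel$ and the logarithmic Sobolev constant $\CLS$ are the best constants in
\[
\Var\phi\le\trel\,\cE(\phi),\qquad \Ent(\phi^2)\le\CLS\,\cE(\phi).
\]
With $\|\cdot\|$ the total variation distance, the mixing time and the half-life of the entropy are
\begin{align*}
\tmix&=\min\bigl\{t:\ \|P_t(\sigma,\cdot)-\mu\|\le\tfrac14\ \text{ for all }\sigma\bigr\},\\
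\tent&=\min\bigl\{t:\ \Ent(P_tf)\le\tfrac12\Ent f\ \text{ for all }f\ge0\bigr\}.
\end{align*}
We recall in Section \ref{sec:entropy} that
\begin{equation}\label{eq:times}
\tent\le\min(\tmix,\CLS).
\end{equation}

\subsection{Main results}

\begin{thm}\label{thm:main}
For every $d\ge1$, every interaction and every $k$, exactly one of the following holds.
\begin{enumerate}[\rm(A)]
\item There is $C$ such that $\CLS\le C$ and $\tmix\le C\log L$ on every torus $\bbT_L$.
\item There are $c>0$ and $L_0$ such that in every box of side $L\ge L_0$, with any boundary condition,
\[
\min(\tmix,\CLS)\ \ge\ \tent\ \ge\ c\,\frac{L^2}{(\log L)^2}.
\]
\end{enumerate}
In case {\rm(A)} the Gibbs measure on $\bbZ^d$ is unique. More precisely, changing the fixed boundary condition of a cube of side $L$ changes the law of the concentric cube of side $L/2$ by at most $C'e^{-c'L}$ in total variation.
\end{thm}

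\begin{rem}
By the last statement, (B) holds whenever there is more than one Gibbs measure. The phases need not be known, periodic, related by a symmetry, or separated by a positive surface tension. Case (A) makes no claim about the dynamics with fixed boundary conditions, since a phase transition may take place along the boundary.
\end{rem}

In the plane the spectral gap obeys a dichotomy as well.

\begin{thm}\label{thm:gap}
Let $d=2$. In case {\rm(B)} there is $c>0$ such that, in every box of sufficiently large side $L$ and with any boundary condition,
\[
\trel\ \ge\ c\,\frac{L}{(\log L)^3}.
\]
\end{thm}

Both results rest on a comparison between single site updates and block updates, which needs neither a lattice nor translation invariance.

\begin{thm}\label{thm:sweep}
Let $\mu$ be a Markov field with constant $K$. Let $V=U_1\cup\dots\cup U_m$, and let $b\ge\log(2|V|)$ be an integer. There are random sets $W_i$, with $U_i\subset W_i\subset U_i^{+b}$, such that the kernels $\Pi_i=\bbE[E_{W_i}]$ satisfy
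\begin{equation}\label{eq:sweep}
\Ent(\Pi_1\cdots\Pi_mf)\ \le\ 2^{m+1}\Ent(P_tf)+C_1\frac{\sqrt t}{b}\,\Ent f
\end{equation}
for all $f\ge0$ and $t\ge0$. The constant $C_1$ depends only on $m,K,\Delta$ and $k$.
\end{thm}

\section{Entropy inequalities}\label{sec:entropy}

We write $H(\omega|\nu)$ for the relative entropy, and $H_A(\omega|\nu)$ for that of the marginals on $A$. We freely use the chain rule, joint convexity, the data processing inequality, Pinsker's inequality $2\|\omega-\nu\|^2\le H(\omega|\nu)$, and the variational bound
\begin{equation}\label{eq:var}
\omega(F)\le H(\omega|\mu)+\log\mu(e^F).
\end{equation}

\begin{pro}[\cite{CIR}]\label{pro:dob}
Let $\kappa$ be a Markov kernel between finite sets, with $\|\kappa(x,\cdot)-\kappa(x',\cdot)\|\le\eta$ for all $x,x'$. Then $H(p\kappa|q\kappa)\le\eta H(p|q)$ for all probability measures $p,q$.
\end{pro}

Applied to $P_{\tmix}$ with $\eta=1/2$, this gives $\tent\le\tmix$. The other half of \eqref{eq:times} follows from the standard estimate \cite{DSC}
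\begin{equation}\label{eq:decay}
\Ent(P_tf)\le e^{-4t/\CLS}\Ent f .
\end{equation}
Every density has entropy at most $K|V|$. Hence \eqref{eq:decay} also shows that a bounded $\CLS$ implies $\tmix=O(\log|V|)$.

The next lemma is a weak triangle inequality. It comes from a known comparison with the Hellinger distance (see \cite{BiMa}).

\begin{lem}\label{lem:triangle}
Let $p,q,r$ be probability measures on a finite set, with $p\le e^Mr$. Then
\[
H(p|r)\le2(2+M)\bigl(H(p|q)+H(q|r)\bigr).
\]
\end{lem}

\begin{proof}
For $v>0$ one has $2v^2\log v-v^2+1\le(2+2\log_+v)(v-1)^2$. To check this, use $\log v\le(v-1)-(v-1)^2/2$ when $v\le1$, and $\log v\le(v^2-1)/(2v)$ when $v\ge1$. Taking $v^2=p/r$ and integrating against $r$ gives $H(p|r)\le(2+M)\sum(\sqrt p-\sqrt r)^2$. We conclude with the triangle inequality in $\ell^2$ and the bound $\sum(\sqrt p-\sqrt q)^2\le H(p|q)$.
\end{proof}

Finally, a function with a small gradient cannot change quickly unless much entropy is dissipated.

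\begin{lem}\label{lem:speed}
Let $f$ be a positive density and $\omega_s=(P_sf)\mu$. If $\sum_y\omega_s((\delta_yF)^2)\le\Gamma$ for all $s\le t$, then
\[
|\omega_0(F)-\omega_t(F)|\le\bigl(k|\Sigma|\,\Gamma\,t\,\Ent f\bigr)^{1/2}.
\]
\end{lem}

\begin{proof}
For an ordered pair $\sigma\sim\sigma'$ let $p=\omega_s(\sigma)c(\sigma,\sigma')$ and $p'=\omega_s(\sigma')c(\sigma',\sigma)$. Summing over such pairs and using reversibility,
\begin{align*}
\frac d{ds}\omega_s(F)&=\frac12\sum(p-p')\bigl(F(\sigma')-F(\sigma)\bigr),\\
I_s:=-\frac d{ds}\Ent(P_sf)&=\frac12\sum(p-p')\log\frac p{p'} .
\end{align*}
Since $(p-p')^2\le\frac12(p+p')(p-p')\log(p/p')$, the Cauchy--Schwarz inequality gives $|\frac d{ds}\omega_s(F)|^2\le k|\Sigma|\,\Gamma I_s$. It remains to integrate, using $\int_0^tI_s\,ds\le\Ent f$.
\end{proof}

\section{The test function}\label{sec:test}

We work in the setting of Theorem \ref{thm:sweep}. In this section $C$ denotes constants which depend only on $m,K,\Delta$. The random sets are snapshots of Richardson's growth process \cite{Ri}.

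\begin{lem}\label{lem:eden}
For every $U\subset V$ there is a random set $W$ such that:
\begin{enumerate}[\rm(a)]
\item $U\subset W\subset U^{+b}$;
\item $\bbP(y\in\partial W)\le C/b$ for every $y$;
\item for every non-increasing set function $h\ge0$,
\[
\bbE\sum_{y\in\partial W}\bigl(h(W)-h(W\cup\{y\})\bigr)\le\frac Cb\,h(\emptyset).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Give each site a Poisson clock of rate one. Start from $X_0=U$, and add $y$ to $X_s$ when its clock rings while $y\in\partial X_s$. Let $\theta=b/(e^2\Delta)$. If $X_\theta\not\subset U^{+b}$, then the clocks along some self-avoiding path of $b$ sites ring in order before time $\theta$. This has probability at most
\begin{equation}\label{eq:paths}
|V|\,\frac{(\Delta\theta)^b}{b!}\le|V|e^{-b}\le\frac12 .
\end{equation}
Let $s$ be uniform on $[0,\theta]$ and independent of the clocks. Let $W$ have the law of $X_s$ conditioned on $X_s\subset U^{+b}$. The conditioning multiplies the expectation of a non-negative quantity by at most $2$.

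The time that a site spends in the boundary has mean at most one, so (b) holds with the bound $2/\theta$. By Dynkin's formula,
\[
\bbE\int_0^\theta\sum_{y\in\partial X_s}\bigl(h(X_s)-h(X_s\cup\{y\})\bigr)ds=h(U)-\bbE h(X_\theta)\le h(\emptyset).
\]
This gives (c) with the factor $2/\theta$.
\end{proof}

Let $W_i$ be the random set associated with $U_i$, and define a nonlinear version of $\Pi_i$ by
\[
\cS_i\phi=\bbE\bigl[\log E_{W_i}(e^{\phi/2})\bigr].
\]
Fix a positive density $f$ and let $g=\Pi_1\cdots\Pi_mf$. The test function is $F=F_m$, where
\begin{equation}\label{eq:test}
F_0=\log\frac{1+g}2,\qquad F_i=\cS_iF_{i-1}\quad(1\le i\le m).
\end{equation}
We will show that it has three properties:
\begin{enumerate}[\bf i)]
\item $\mu(fF)\ge2^{-m-1}\Ent g$;
\item $\mu(e^F)\le1$;
\item for \emph{every} probability measure $\omega$,
\[
\sum_y\omega\bigl((\delta_yF)^2\bigr)\le\frac C{b^2}\bigl(H(\omega|\mu)+\Ent f\bigr).
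\]
\end{enumerate}

Here is the reason for {\bf iii)}. The operation $\cS_i$ removes the gradient on $U_i$ and creates a new one on $\partial W_i$. A given site lies on that boundary with probability of order $1/b$, which gives one factor $1/b$. The squared gradient at such a site is bounded by the entropy that is lost when the site is absorbed. These losses add up to at most the total entropy over a growth time of order $b$, which gives the second factor.

Property {\bf iii)} says that the gradient is paid for by free energy. For the Ising model, the test function of \cite{BM} has a property of this kind because its gradient is carried by the interface. Averaging over nested regions goes back to the free energy arguments of \cite{HS}, and the telescoping of entropy losses is the mechanism of the pinning lemma \cite{Mon}.

\subsection{The mean and the exponential moments}

By Jensen's inequality $\cS_i\phi\ge\frac12\Pi_i\phi$, so that $F\ge2^{-m}\Pi_m\cdots\Pi_1F_0$. The kernels $\Pi_i$ are self-adjoint, and $F_0\ge\frac12\log g$. Therefore
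\[
\mu(fF)\ge2^{-m}\mu(gF_0)\ge2^{-m-1}\Ent g,
\]
which is {\bf i)}. Jensen's inequality also gives
\begin{equation}\label{eq:mom}
\mu(e^{\pm\cS_i\phi})\le\mu(e^{\pm\phi/2})\le\mu(e^{\pm\phi})^{1/2}.
\end{equation}
Since $\mu(e^{F_0})=1$, this proves {\bf ii)}.

Set $\cZ(\phi)=\log\mu(e^\phi)+\log\mu(e^{-\phi})\ge0$. Using $\mu(g)=1$, we find
\[
\cZ(F_0)\le\mu\Bigl(\frac2{1+g}\Bigr)-1=\mu\Bigl(\frac{(1-g)^2}{2(1+g)}\Bigr)\le\mu\bigl((1-\sqrt g)^2\bigr)\le\Ent g\le\Ent f .
\]
By \eqref{eq:mom} it follows that
\begin{equation}\label{eq:Z}
\cZ(F_i)\le\Ent f\qquad(0\le i\le m).
\end{equation}

\subsection{A uniform bound on the gradient}

Changing one spin outside $W$ multiplies $\mu(\sigma_W|\sigma_{W^c})$ by at most $e^{2K}$. Hence, for $\psi>0$,
\[
\|\delta_y\log E_W\psi\|_\infty\le\|\delta_y\log\psi\|_\infty+2K,
\]
and the left side vanishes if $y\in W$. Bounds on ratios survive averaging. So the same inequality holds for $\Pi_i$ in place of $E_W$, with a vanishing left side if $y\in U_i$. Every site belongs to some $U_i$, and therefore
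\[
\|\delta_yF_0\|_\infty\le\|\delta_y\log g\|_\infty\le2mK .
\]
Moreover $\|\delta_y\cS_i\phi\|_\infty\le\frac12\|\delta_y\phi\|_\infty+2K$. By induction,
\begin{equation}\label{eq:J}
\|\delta_yF_i\|_\infty\le J:=2(m+1)K\qquad\text{for all $y$ and $i$.}
\end{equation}

\subsection{The mean square of the gradient}

We prove by induction on $i$ that, with $Y_i=U_1\cup\dots\cup U_i$,
\begin{equation}\label{eq:ind}
\sum_{y\in Y_i}\omega\bigl((\delta_yF_i)^2\bigr)\le\frac C{b^2}\bigl(H(\omega|\mu)+\Ent f\bigr)\qquad\text{for all }\omega .
\end{equation}
The case $i=0$ is empty, and the case $i=m$ is {\bf iii)}. Assume \eqref{eq:ind} for $i-1$, and fix $\omega$. Write
\[
\phi=F_{i-1},\qquad W=W_i,\qquad G_W=\log E_W(e^{\phi/2}),\qquad \nu=\frac{e^{\phi/2}}{\mu(e^{\phi/2})}\,\mu .
\]
We have $\delta_yF_i\le\bbE[\delta_yG_W]$, and $\delta_yG_W=0$ for $y\in W$. In particular the sites of $U_i$ contribute nothing to \eqref{eq:ind}. For the other sites, the Cauchy--Schwarz inequality and Lemma \ref{lem:eden}(b) give
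\begin{equation}\label{eq:split}
(\delta_yF_i)^2\le\frac Cb\,\bbE\bigl[1_{\{y\in\partial W\}}(\delta_yG_W)^2\bigr]+2\,\bbE\bigl[1_{\{y\notin W^{+1}\}}(\delta_yG_W)^2\bigr].
\end{equation}

\smallskip\noindent\emph{Sites on the boundary.}
Fix $W$ and $y\in\partial W$, and let $A=W^c\setminus\{y\}$. Denote by $\bar\mu,\bar\nu,\bar\omega$ the laws of $\sigma_y$ given $\sigma_A$ under $\mu,\nu,\omega$. The function $e^{G_W}$ is a constant multiple of $\nu(\sigma_{W^c})/\mu(\sigma_{W^c})$. Hence $G_W(\sigma^{y,a})$ equals $\log(\bar\nu(a)/\bar\mu(a))$ plus a term which does not depend on $a$. By \eqref{eq:J}, the atoms of $\bar\mu$ and $\bar\nu$ are at least $e^{-K-J/2}$. With Pinsker's inequality we get, $\omega$-almost surely,
\[
(\delta_yG_W)^2\le C\|\bar\nu-\bar\mu\|^2\le C\bigl(H(\bar\omega|\bar\mu)+H(\bar\omega|\bar\nu)\bigr).
\]
Let $h(X)=H_{X^c}(\omega|\mu)+H_{X^c}(\omega|\nu)$. This is a non-increasing function of $X$, and the chain rule gives
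\[
\omega\bigl((\delta_yG_W)^2\bigr)\le C\bigl(h(W)-h(W\cup\{y\})\bigr).
\]
By Lemma \ref{lem:eden}(c), the first term of \eqref{eq:split}, summed over $y$ and integrated against $\omega$, is at most $Cb^{-2}h(\emptyset)$. This has the form required in \eqref{eq:ind}, because \eqref{eq:var} and \eqref{eq:Z} yield
\[
H(\omega|\nu)=H(\omega|\mu)+\tfrac12\omega(-\phi)+\log\mu(e^{\phi/2})\le\tfrac32H(\omega|\mu)+\tfrac12\Ent f .
\]

\smallskip\noindent\emph{Sites away from $W$.}
If $y\notin W^{+1}$, then $\mu(\sigma_W|\sigma_{W^c})$ does not depend on $\sigma_y$. Therefore
\[
e^{G_W(\sigma^{y,a})-G_W(\sigma)}=\nu\bigl(e^{(\phi(\sigma^{y,a})-\phi(\sigma))/2}\,\big|\,\sigma_{W^c}\bigr).
\]
Using Jensen's inequality for the lower bound, and then \eqref{eq:J}, we obtain
\[
\delta_yG_W\le2\log\nu\bigl(e^{\delta_y\phi/2}\,\big|\,\sigma_{W^c}\bigr)\le e^{J/2}\,\nu(\delta_y\phi\,|\,\sigma_{W^c}).
\]
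Thus $\omega((\delta_yG_W)^2)\le e^J\omega^W((\delta_y\phi)^2)$, where
\[
\omega^W(\sigma)=\omega(\sigma_{W^c})\,\nu(\sigma_W|\sigma_{W^c}).
\]
The measure $\omega^W$ does not depend on $y$. So we may sum over $y\in Y_{i-1}$ and apply the induction hypothesis to $\omega^W$. It only remains to bound its entropy. By the chain rule, the inequality $G_W\ge\frac12E_W\phi$, and \eqref{eq:var},
\begin{align*}
H(\omega^W|\mu)&=H_{W^c}(\omega|\mu)+\tfrac12\omega^W(\phi)-\omega(G_W)\\
&\le H(\omega|\mu)+\tfrac12\bigl(H(\omega^W|\mu)+\log\mu(e^\phi)\bigr)+\tfrac12\bigl(H(\omega|\mu)+\log\mu(e^{-\phi})\bigr).
\end{align*}
Together with \eqref{eq:Z}, this gives $H(\omega^W|\mu)\le3H(\omega|\mu)+\Ent f$. The proof of \eqref{eq:ind} is complete.

\section{Proof of Theorems \ref{thm:main}, \ref{thm:gap} and \ref{thm:sweep}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:sweep}}

By homogeneity and continuity we may assume that $f$ is a positive density. Let $\omega_s=(P_sf)\mu$. Since $H(\omega_s|\mu)\le\Ent f$, property {\bf iii)} allows us to take $\Gamma=Cb^{-2}\Ent f$ in Lemma \ref{lem:speed}. By {\bf ii)} and \eqref{eq:var} we have $\omega_t(F)\le\Ent(P_tf)$. Hence, by {\bf i)},
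\[
2^{-m-1}\Ent g\le\omega_0(F)\le\Ent(P_tf)+C\,\frac{\sqrt{kt}}b\,\Ent f .
\]
This is \eqref{eq:sweep}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

From now on $m=2^d$, and constants may depend on $d$, $k$ and the interaction.

We use the following \emph{checkerboard of scale $a$} in a box of side $L\ge2aR$. Cut $\{1,\dots,L\}$ into $2\lfloor L/(2aR)\rfloor$ intervals with lengths in $[aR,2aR]$, and color them alternately with two colors. Products of intervals are called \emph{cells}, and they come in $m$ colors. Let $U_i$ be the union of the cells of color $i$. A cell has diameter at most $2a$. Distinct cells of the same color are at distance at least $a+1$, on the torus as well as in the cube.

Call a set \emph{$r$-fine} if each of its connected components $X$ satisfies $\diam X^{+1}\le r$. The following criterion is proved in Section \ref{sec:criterion}.

\begin{pro}\label{pro:criterion}
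There are $\gep_0>0$ and $L_1$ with the following property. Suppose that in some box of side $L\ge L_1$ there are $n$ random $r$-fine sets, with $1\le nr\le\gep_0L$, such that the successive heat baths on these sets send every initial configuration to a law within $L^{-3d}$ of $\mu$ in total variation. (The law is averaged over the sets.) Then $\CLS$ is bounded uniformly over all tori.
\end{pro}

Alternatives (A) and (B) exclude each other. So it is enough to find $c>0$ such that (A) holds as soon as one box of large side $L$ satisfies $\tent\le cL^2/(\log L)^2$. Let $s$ be the least integer with $2^{-s}KL^d\le L^{-6d}$, and set
\begin{equation}\label{eq:b}
b=\Bigl\lfloor\frac{\gep_0L}{10(ms+1)}\Bigr\rfloor .
\end{equation}
Then $b$ is of order $L/\log L$. For large $L$ we have $b\ge\log(2L^d)$ and $6bR\le L$.

Apply Theorem \ref{thm:sweep} to the checkerboard of scale $3b$. Each component of $W_i$ lies in the $b$-neighborhood of a single cell, so $W_i$ is $10b$-fine. Take $t=(m+3)\tent$ in \eqref{eq:sweep}. If $c$ is small, then $C_1\sqrt t/b\le1/4$, and we get
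\[
\Ent(\Pi_1\cdots\Pi_mf)\le\tfrac12\Ent f\qquad\text{for all }f\ge0 .
\]
The heat baths on independent copies of $W_m,\dots,W_1$ transform a density $f$ into $\Pi_1\cdots\Pi_mf$. After $s$ independent sweeps, the relative entropy is at most $L^{-6d}$ for every initial configuration. By Pinsker's inequality, Proposition \ref{pro:criterion} applies with $n=ms$ and $r=10b$. With \eqref{eq:decay} this proves (A).

The last statement of the theorem follows from (A) by the usual light cone argument. We may use the heat bath rates, since this changes $\CLS$ only by a constant factor. Embed the cube in $\bbT_{2L}$. Start from the prescribed boundary condition outside the cube, and from the corresponding Gibbs measure inside. This law is stationary if only the sites of the cube are updated. Couple that process with the full dynamics on the torus, using the same clocks and the same random numbers. Counting paths as in \eqref{eq:paths}, we see that for small $\gamma>0$ the two processes agree on the central cube at time $\gamma L$, except with exponentially small probability. By \eqref{eq:decay}, the full dynamics is then exponentially close to the Gibbs measure of the torus, whatever the boundary condition. This proves the bound, and uniqueness follows from the DLR equations. \qed

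\subsection{Proof of Theorem \ref{thm:gap}}

Let $d=2$, and suppose that one box of large side $L$ satisfies $\trel\le cL/(\log L)^3$. We show that (A) holds if $c$ is small. Keep $s$, $b$ and the sets $W_i$ as above.

Let $\mathcal G$ be the grid of sites having a coordinate congruent to one of $1,\dots,R$ modulo $bR$. Its complement is $10b$-fine, and $|\mathcal G|\le4L^2/b$. We begin with the heat bath on $\mathcal G^c$. From any initial configuration, the resulting density is at most $e^M$, where $M=4KL^2/b$. Later heat baths preserve this bound.

For a density $f\le e^M$ and for $t=M\trel$,
\[
\Ent(P_tf)\le\Var(P_tf)\le e^{-2M}\mu(f^2)\le e^{-M}.
\]
Moreover $t/b^2=4KL^2\trel/b^3$, so that $C_1\sqrt t/b\le1/2$ if $c$ is small. By \eqref{eq:sweep}, the entropy after $s$ sweeps is at most
\[
2^{-s}M+2^{m+2}e^{-M}\le2L^{-6d}
\]
for large $L$. Proposition \ref{pro:criterion} now applies with $n=ms+1$ and $r=10b$. \qed

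\section{A finite size criterion}\label{sec:criterion}

In this section we prove Proposition \ref{pro:criterion}. Set
\[
\rho=nr,\qquad\gep=L^{-3d},\qquad a=(4m+12)\rho,\qquad\gep_0=\frac1{6R(4m+12)},
\]
so that $3aR\le L/2$.

The heat bath on a box forgets the spins inside it, but it may spread the influence of one boundary spin along the whole boundary. We first build an update which forgets a box and, with high probability, has a short range. It erases the box and then repairs it. Erasing and repairing the cells of a colored cover is also the scheme of \cite{BK} for preparing thermal states. We then follow the entropy backwards through these updates, by a variant of the percolation bound of Polyanskiy and Wu \cite{PW}.

\subsection{An update that forgets a box}

A map $\sT$ on configurations has \emph{range} $\ell$ if each $(\sT\sigma)_x$ depends only on the spins within distance $\ell$ of $x$. It \emph{acts on $Q$} if it changes only spins in $Q$, and their new values depend only on $\sigma_{Q^{+1}}$.

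\begin{lem}\label{lem:gate}
Let $N\ge L$, and let $D$ be a cell of the checkerboard of scale $a$ on $\bbT_N$. Put $B=D^{+2m\rho}$ and $Q=B^{+(3\rho+2)}$. Let $\cT$ be the finite set of maps which act on $Q$, have range $2\rho$, and do not depend on $\sigma_B$. There is a kernel $\kappa(\sigma,\cdot)$ with values in $\cT$, depending only on $\sigma_{Q^{+1}}$, such that:
\begin{enumerate}[\rm(a)]
\item $\|\kappa(\sigma,\cdot)-\kappa(\sigma',\cdot)\|\le6\gep$ for all $\sigma,\sigma'$;
\item the operator $\Psi f(\sigma)=\sum_{\sT}\kappa(\sigma,\sT)f(\sT\sigma)$ satisfies $E_Q\Psi=E_Q$;
\item $\Psi f\ge\gep E_Qf$ for all $f\ge0$.
\end{enumerate}
\end{lem}

\begin{proof}
We have $Q^{+1}\subset D^{+a/2}$, so the sides of $Q^{+1}$ are at most $3aR\le L/2$. The statement involves only the spins in $Q^{+1}$ and the Gibbs measures on $Q$ with fixed boundary conditions. By translation invariance we may therefore place $Q^{+1}$ at the center of the box given in Proposition \ref{pro:criterion}. In this proof, $\mu$ is the Gibbs measure of that box.

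Realize each of the $n$ heat baths as a random map, with independent randomness on each component. Their composition $\sM$ is a random map of range $\rho$, and it sends every law to within $\gep$ of $\mu$. For a set $Z$, let $\sM^Z$ be obtained by skipping the components which are not contained in $Z$. It acts on $Z$, has range $\rho$, and preserves $\mu$. If $A^{+\rho}\subset Z$, then:
\begin{enumerate}[\rm(1)]
\item $\sM^Z\sigma$ and $\sM\sigma$ agree on $A$, for every $\sigma$;
\item if the density of a law depends only on $\sigma_A$, its images under $\sM^Z$ and $\sM$ coincide.
\end{enumerate}
For (1), the two maps agree after $j$ steps at every site whose $jr$-neighborhood lies in $Z$. For (2), fix the sets. After $j$ steps the density depends only on the spins in $A^{+jr}$. At the next step, the components which miss $A^{+jr}$ leave it unchanged. The other components lie, with their boundaries, in $A^{+(j+1)r}\subset Z$.

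Let $B_1=B^{+\rho}$ and $B_2=B_1^{+(\rho+1)}$, so that $Q=B_2^{+(\rho+1)}$. Starting from $\sigma$, we perform three steps.

\smallskip\noindent\emph{Step 1.} Apply $\sM^Q$. This preserves $\mu$. By (1), the law of the result on $B_2^{+1}$ is within $\gep$ of that of $\mu$, whatever $\sigma$ is.

\smallskip\noindent\emph{Step 2.} Set all spins in $B_1$ to a fixed value $o$, and then apply an independent copy of $\sM^{B_2}$. Call this random map $\sR$, and let $\mu'$ be the image of $\mu$ under $\sR$. The erasure turns $\mu$ into the law with density
\[
1_{\{\sigma_{B_1}\equiv o\}}\big/\mu(\sigma_{B_1}\equiv o\,|\,\sigma_{B_1^c}),
\]
which depends only on the spins in $B_1^{+1}$. By (2) we get $\|\mu'-\mu\|\le\gep$.

\smallskip\noindent\emph{Step 3.} The laws $\mu'$ and $\mu$ have the same marginal on $B_2^c$, and their conditional laws on $B_2$ depend only on $\sigma_{\partial B_2}$. For each value of $\sigma_{\partial B_2}$ choose a maximal coupling of these conditional laws, and use it to correct the configuration in $B_2$. This sends $\mu'$ to $\mu$. Under $\mu'$ it changes the configuration with probability at most $\gep$.

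\smallskip
Together the three steps preserve $\mu$. Given the output of Step 1, the probability that Step 3 makes a change is a function of the spins in $B_2^{+1}$. This function takes values in $[0,1]$ and has $\mu$-mean at most $\gep$. Hence Step 3 makes a change with probability at most $2\gep$, for \emph{every} $\sigma$.

We now define the random map $\sT$, whose law is $\kappa(\sigma,\cdot)$. With probability $\gep$, sample a configuration from $\mu(\cdot\,|\sigma_{Q^c})$, and let $\sT$ overwrite $Q$ with it. Otherwise run the three steps from $\sigma$. If Step 3 makes no change, let $\sT=\sR\circ\sM^Q$. If it does, let $\sT$ be $\sR\circ\sM^Q$ followed by overwriting $B_2$ with the configuration that Step 3 produced. The configurations used for overwriting are constants in the definition of the map $\sT$. Only the law of $\sT$ depends on $\sigma$, and it does so through $\sigma_{Q^{+1}}$.

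In all cases $\sT\in\cT$. Indeed, the spins in $B$ affect the output of $\sM^Q$ only in $B_1$, which is then erased. The law $\kappa(\sigma,\cdot)$ is within $3\gep$ of the law of $\sR\circ\sM^Q$, which does not depend on $\sigma$. This gives (a). The kernel $\Psi$ preserves $\mu$ and changes only spins in $Q$, which gives (b). The first branch in the definition of $\sT$ gives (c).
\end{proof}

\subsection{The entropy of the marginals}

From now on $\mu$ is the Gibbs measure of $\bbT_N$, with $N\ge L$. Let
\[
M=2KL^d+\log(1/\gep),\qquad\lambda=2(2+M),\qquad\eta=6\gep\lambda .
\]
Then $\lambda\eta=O(L^{-d})$, and in particular $\eta<1$ if $L_1$ is large. For the update of Lemma \ref{lem:gate} and for $A\subset\bbT_N$, define
\[
A^*=(A\setminus Q)\cup\Bigl(\bigl((A\cap Q)^{+2\rho}\cap Q^{+1}\bigr)\setminus B\Bigr).
\]
For every $\sT\in\cT$, the configuration $(\sT\sigma)_A$ is a function of $\sigma_{A^*}$.

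\begin{lem}\label{lem:step}
Let $f$ be a positive density and $g=\Psi f$. Then
\[
\Ent f_A\le(1-\eta)\Ent g_{A^*}+\eta\Ent g_{A^*\cup Q^{+1}}+\lambda\,(\Ent f-\Ent g).
\]
If $A\cap Q=\emptyset$, then $f_A=g_A$.
\end{lem}

\begin{proof}
The last claim follows from Lemma \ref{lem:gate}(b). For the inequality, consider the two probability measures
\[
\pi(\sigma,\sT)=\mu(\sigma)\kappa(\sigma,\sT),\qquad\pi'(\sigma,\sT)=f(\sT\sigma)\,\pi(\sigma,\sT).
\]
The law of $\sT\sigma$ is $\mu$ under $\pi$ and $f\mu$ under $\pi'$, and $H(\pi'|\pi)=\Ent f$. Under $\pi'$ the law of $\sigma$ is $g\mu$, and the conditional law of $\sT$ is $\kappa'(\sigma,\sT)=\kappa(\sigma,\sT)f(\sT\sigma)/g(\sigma)$. By the chain rule,
\begin{equation}\label{eq:loss}
\pi'\Bigl(H\bigl(\kappa'(\sigma,\cdot)\,\big|\,\kappa(\sigma,\cdot)\bigr)\Bigr)=\Ent f-\Ent g .
\end{equation}
Given $\sigma_{A^*}$, define three laws on $\cT$ by
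\[
p_1=\pi'\bigl(\kappa'(\sigma,\cdot)\,\big|\,\sigma_{A^*}\bigr),\quad
p_2=\pi'\bigl(\kappa(\sigma,\cdot)\,\big|\,\sigma_{A^*}\bigr),\quad
p_3=\mu\bigl(\kappa(\sigma,\cdot)\,\big|\,\sigma_{A^*}\bigr).
\]
Since $(\sT\sigma)_A$ is a function of the pair $(\sigma_{A^*},\sT)$, data processing gives
\begin{equation}\label{eq:dp}
\Ent f_A\le\Ent g_{A^*}+\pi'\bigl(H(p_1|p_3)\bigr).
\end{equation}

The configurations $\sT\sigma$ and $\sigma$ agree outside $Q$. So, by Lemma \ref{lem:gate}(c),
\[
f(\sT\sigma)\le e^{K|Q|}E_Qf(\sigma)\le\gep^{-1}e^{K|Q|}g(\sigma),
\]
and hence $p_1\le\gep^{-1}e^{K|Q|}p_2$. The laws $p_2$ and $p_3$ are the images under $\kappa$ of the conditional laws of $\sigma_{Q^{+1}}$ given $\sigma_{A^*}$, under $g\mu$ and $\mu$ respectively. The second of these gives mass at least $e^{-K|Q^{+1}|}$ to each compatible configuration. Therefore $p_2\le e^{K|Q^{+1}|}p_3$, and $p_1\le e^Mp_3$. Lemma \ref{lem:triangle} now yields
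\[
H(p_1|p_3)\le\lambda\bigl(H(p_1|p_2)+H(p_2|p_3)\bigr).
\]
By joint convexity and \eqref{eq:loss}, $\pi'(H(p_1|p_2))\le\Ent f-\Ent g$. By Proposition \ref{pro:dob}, Lemma \ref{lem:gate}(a) and the chain rule,
\[
\pi'\bigl(H(p_2|p_3)\bigr)\le6\gep\bigl(\Ent g_{A^*\cup Q^{+1}}-\Ent g_{A^*}\bigr).
\]
Inserting these bounds in \eqref{eq:dp} proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{pro:criterion}}

List the cells of $\bbT_N$ color by color, and repeat the list periodically. We call one period a \emph{round}. Let $\Psi_j$ and $Q_j$ be the update and the set attached to the $j$-th entry. The sets $Q^{+1}$ attached to distinct cells of the same color are disjoint, since $Q^{+1}\subset D^{+a/2}$. Fix a positive density $f^{(0)}=f$, and let $f^{(j)}=\Psi_jf^{(j-1)}$.

Mark each index $j$ independently with probability $\eta$. Define random sets $A_j$ as follows. Start from $A_0=\bbT_N$. If $A_{j-1}$ misses $Q_j$, let $A_j=A_{j-1}$. Otherwise let $A_j=A_{j-1}^*$ if $j$ is unmarked, and $A_j=A_{j-1}^*\cup Q_j^{+1}$ if $j$ is marked. The functions $f^{(j)}$ are not random, so iterating Lemma \ref{lem:step} gives, for every $l$,
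\begin{equation}\label{eq:iter}
\Ent f\le\bbE\bigl[\Ent f^{(l)}_{A_l}\bigr]+\lambda\sum_{j=1}^l\bbP(A_{j-1}\cap Q_j\ne\emptyset)\bigl(\Ent f^{(j-1)}-\Ent f^{(j)}\bigr).
\end{equation}
The entropy differences are non-negative, and their sum is at most $\Ent f$.

\smallskip\noindent\emph{The random set is sparse after each round.}
Consider a site of the random set just after color $i$ has been treated. Either it lies in $Q_j^{+1}$ for a marked $j$ of that color and round, or it lies outside $U_i^{+2m\rho}$ and within distance $2\rho$ of the set as it was before color $i$.

Suppose that $x$ belongs to the set at the end of a round, and that no marked $j$ of this round has $Q_j^{+1}$ within distance $2m\rho$ of $x$. Going backwards through the colors, we find for each $i$ a site outside $U_i^{+2m\rho}$ and within distance $2(m-i)\rho$ of $x$. Then $x$ belongs to no $U_i$, which is impossible. So every site of the set at the end of a round is within distance $2m\rho$ of a marked $Q_j^{+1}$ of that round.

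This has two consequences. First, a round without marks empties the set, and the empty set is absorbing. Hence the first term in \eqref{eq:iter} tends to $0$ as $l\to\infty$. Second, during one color the set advances by at most $\diam Q^{+1}\le3a$. So if $j$ comes after the first round and $A_{j-1}$ meets $Q_j$, then some marked $j'$ of the previous round has $Q_{j'}^{+1}$ within distance $4ma$ of $Q_j$. The number of candidates for $j'$ is bounded by a constant $C_d$ which depends only on $d$. Thus
\[
\bbP(A_{j-1}\cap Q_j\ne\emptyset)\le C_d\,\eta\qquad\text{after the first round.}
\]

Choose $L_1$ so large that $C_d\lambda\eta\le1/2$. The indices after the first round then contribute at most $\frac12\Ent f$ to \eqref{eq:iter}. Let $\Theta_i$ be the product of the updates of color $i$, and put $h_0=f$ and $h_i=\Theta_ih_{i-1}$. We have shown that
\begin{equation}\label{eq:contr}
\Ent f\le2\lambda\sum_{i=1}^m\bigl(\Ent h_{i-1}-\Ent h_i\bigr).
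\end{equation}

\smallskip\noindent\emph{Comparison with the Dirichlet form.}
Below, $C_L$ denotes constants which may depend on $L$ but not on $N$. Let $\mathcal Q_i$ be the union of the sets $Q$ of color $i$. By Lemma \ref{lem:gate}(b) we have $E_{\mathcal Q_i}\Theta_i=E_{\mathcal Q_i}$. Hence, for $h>0$,
\begin{equation}\label{eq:loc1}
\Ent h-\Ent(\Theta_ih)\le\Ent h-\Ent(E_{\mathcal Q_i}h)\le C_L\,\cE(\sqrt h).
\end{equation}
For the last step, note that the middle term is the mean entropy of $h$ under $\mu(\cdot\,|\sigma_{\mathcal Q_i^c})$. This conditional measure is a product over the sets $Q$. Each factor satisfies a logarithmic Sobolev inequality with constant $C_L$, and this inequality tensorizes.

Next, fix a site $y$. Let $Z_y$ be the set $Q^{+1}$ of color $i$ which contains $y$ if there is one, and $Z_y=\{y\}$ otherwise. If $\sigma$ and $\sigma'$ differ only at $y$, their images under $\Theta_i$ can be coupled so as to agree outside $Z_y$. Let $\osc_Z$ denote the oscillation over the spins in $Z$. Minkowski's inequality gives
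\[
\Bigl|\sqrt{\Theta_ih(\sigma)}-\sqrt{\Theta_ih(\sigma')}\Bigr|^2\le\Theta_i\bigl((\osc_{Z_y}\sqrt h)^2\bigr)(\sigma).
\]
We integrate this against $\mu$, which is invariant under $\Theta_i$. Changing the spins of $Z_y$ one at a time shows that
\[
\mu\bigl((\osc_{Z_y}\sqrt h)^2\bigr)\le C_L\sum_{z\in Z_y}\mu\bigl((\delta_z\sqrt h)^2\bigr).
\]
Summing over $y$, we get
\begin{equation}\label{eq:loc2}
\cE\bigl(\sqrt{\Theta_ih}\bigr)\le C_L\,\cE(\sqrt h).
\end{equation}

By \eqref{eq:contr}, \eqref{eq:loc1} and \eqref{eq:loc2}, $\Ent f\le C_L\,\cE(\sqrt f)$ on every torus $\bbT_N$ with $N\ge L$. There are only finitely many smaller tori, so Proposition \ref{pro:criterion} follows. \qed

\end{document}
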